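\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ha}{\mathcal{H}^{n-1}}
\newcommand{\h}{\mathbf{h}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}

\title[The Gibbs--Thomson law in a supercritical Sobolev space]{The Gibbs--Thomson law with a potential in a supercritical Sobolev space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider phase boundaries of bounded area in $\R^n$ whose mean curvatures are traces of functions bounded in $W^{1,p}$. For every $p>1$, we show that the limit is a $C^2$-rectifiable integral varifold which obeys the same equation, whatever its multiplicity. This was known for $p>n/2$ and is false for $p=1$. As a consequence, the Mullins--Sekerka flow has, in every dimension, global weak solutions satisfying the Gibbs--Thomson law almost everywhere on the phase boundary.
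\end{abstract}

\section{Introduction}
This paper concerns the Gibbs--Thomson law
\begin{equation}\label{GT}
H=-f\,\nu_E\quad\mbox{on }\partial E,
\end{equation}
where $E\subset\Omega\subset\R^n$ ($n\geq2$) is the region occupied by one phase of a material, $\nu_E$ is its outer normal and $H$ is the mean curvature vector of $\partial E$. The function $f$, a temperature or a chemical potential, is defined on all of $\Omega$. In models of phase transition, the energy law bounds the area of $\partial E$ and a Sobolev norm of $f$, and one needs to know whether \eqref{GT} passes to the limit under these bounds. The difficulty is that several sheets of $\partial E$ may collapse onto one. Their orientations alternate, so the weak form of \eqref{GT} can at best give $\theta H=-f\nu_E$ in the limit, with an unknown multiplicity $\theta$. Collapse does occur, even for constant $f$ \cite{GB}.

The basic result on this problem is due to Sch\"atzle \cite{Sch}. He proved that if the potentials are bounded in $W^{1,p}$ with
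\[
p>\frac n2\qquad\Big(\mbox{and }p\geq\frac43\mbox{ if }n=2\Big),
\]
then the limit is an integral varifold satisfying \eqref{GT} without the factor $\theta$. His theorem underlies the weak solutions of the Stefan and Mullins--Sekerka problems constructed by R\"oger \cite{R04,R05}, as well as those of Abels--R\"oger \cite{AR} and Hensel--Stinson \cite{HS}. The natural exponent in these problems is $p=2$, and these results are confined to $n\leq3$. In higher dimensions one has the solutions of Luckhaus--Sturzenhecker \cite{LS}, which assume that no area is lost in the limit, and those of Chen \cite{Chen}, for which the law involves the multiplicity. A version of Sch\"atzle's theorem under integral bounds on the second fundamental form is given by Bellettini \cite{Bel}.

The exponent $n/2$ is the one for which $\|\nabla f\|_{L^p}$ is invariant under the scaling of \eqref{GT}, and it also appears for diffused interfaces. Integrality of the limit was proved for $p>n/2$ by Tonegawa \cite{T05} for a chemical potential, and by Tonegawa--Tsukamoto \cite{TT} for an advection term. R\"oger--Tonegawa \cite{RT} removed the multiplicity from the law for $p>n$. For the related problem of curvature flow with transport, Liu--Tonegawa \cite{LT1,LT2} recently reached the critical case in the plane. We know of no analogue of Sch\"atzle's theorem for $p\leq n/2$. For $p<n/2$ the density ratios need not be bounded, and for $p<2n/(n+2)$ the limit need not even have locally bounded first variation.

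We prove in Theorem \ref{main} that, in spite of this, \eqref{GT} passes to the limit for every $p>1$ in every dimension. The approximating boundaries are assumed to have locally bounded mean curvature, with no uniformity in this bound. The range $p>1$ is optimal. We also find the best integrability exponent of the limit curvature for $2n/(n+2)\leq p<n/2$. In Theorem \ref{MS} we deduce the existence of weak solutions of the Mullins--Sekerka flow for all $n\geq4$.

The proof starts from the idea of \cite{TT}, which has its roots in \cite{Sch,T05}. A monotonicity formula bounds the upper density ratio, and the Meyers--Ziemer inequality turns that bound into a control of the trace of the Sobolev term. In our range the supremum of the density ratios may be infinite, so we treat the ratio as a function of the center. We show that the region where it is large can be cut out at a small cost, not only in area but also in first variation. The theorems of Allard and Menne then apply to what remains. A second argument removes the multiplicity. We press an auxiliary set against the boundary from the inside, by solving an obstacle problem, and show that its boundary is essentially a single sheet which inherits the equation. Barriers obtained by constrained minimization go back to Solomon--White \cite{SW}, and our Lemma \ref{sheet} is a geometric form of the Lewy--Stampacchia inequality.

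Section 2 contains the assumptions, the main theorem and its application. Section 3 gives the density estimates. In Section 4 we prove integrality and the law with multiplicity, and in Section 5 we remove the multiplicity. Section 6 discusses the sharpness of the exponents.

\section{Assumptions and main results}
Open and closed balls are denoted by $U_r(a)$ and $B_r(a)$, and $a$ is omitted when it is the origin. We write $|A|$ for the Lebesgue measure of $A$. For a set $E$ of finite perimeter, $\partial^*E$ is the reduced boundary and $\mu_E:=\Ha\res\partial^*E$. We put $P(E;A):=\mu_E(A)$ and $P(E):=P(E;\R^n)$. The outer normal $\nu_E$ is extended by $0$ outside $\partial^*E$. Standard facts on such sets can be found in \cite{AFP}.

Sobolev functions are identified with their precise representatives, which are defined $\Ha$ a.e.\ and are the $\Ha$ a.e.\ limits of their mollifications. By mollification and truncation,
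\begin{equation}\label{GG}
\int_E\dv(\phi g)=\int\phi\,g\cdot\nu_E\,d\mu_E
\end{equation}
for $g\in C^1_c(\Omega;\R^n)$ and $\phi\in W^{1,1}_{loc}(\Omega)\cap L^1_{loc}(\mu_E)$.

\subsection{Assumptions}
Let $\Omega\subset\R^n$ be bounded and open, and let $1<p<\infty$. We are given sets $E_i\subset\Omega$ of finite perimeter in $\Omega$ and functions $f_i\in W^{1,p}(\Omega)\cap L^\infty_{loc}(\Omega)$ such that
\begin{equation}\label{eq}
\int\big(\dv g-\nu_{E_i}\cdot(\nabla g)\nu_{E_i}\big)\,d\mu_{E_i}=\int_{E_i}\dv(f_ig)
\end{equation}
for all $g\in C^1_c(\Omega;\R^n)$, and
\begin{equation}\label{bd}
P(E_i;\Omega)+\|f_i\|_{W^{1,p}(\Omega)}\leq c_0 .
\end{equation}
By \eqref{GG}, equation \eqref{eq} is the weak form of \eqref{GT}. No estimate below which is uniform in $i$ involves the $L^\infty$ norms of $f_i$. Local boundedness is no restriction for $C^2$ hypersurfaces, since on any compact subset of $\Omega$ one can truncate $f_i$ without changing its trace.

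\subsection{The associated varifolds}
We use the language of \cite{All,Sim}, and all varifolds have dimension $n-1$. A hyperplane $S$ is identified with the orthogonal projection onto it. For a varifold $V$, the weight is $\|V\|$ and the first variation is $\delta V(g)=\int S\cdot\nabla g\,dV(x,S)$. When $\delta V$ is a Radon measure, $-H_V$ denotes the density of its absolutely continuous part with respect to $\|V\|$. Let $V_E$ be the unit density varifold of $\partial^*E$, so that the left-hand side of \eqref{eq} is $\delta V_{E_i}(g)$.

A set $\Gamma$ is \emph{$C^2$-rectifiable} if countably many $C^2$ hypersurfaces $M_k$ cover $\Ha$ almost all of it. Its \emph{approximate mean curvature} $\h_\Gamma$ is defined to be the mean curvature vector of $M_k$ on $\Gamma\cap M_k$. Two $C^2$ hypersurfaces have the same mean curvature vector $\Ha$ a.e.\ on their intersection. Hence $\h_\Gamma$ is well defined $\Ha$ a.e., and
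\begin{equation}\label{loc}
\h_\Gamma=\h_{\Gamma'}\quad\Ha\mbox{ a.e.\ on }\Gamma\cap\Gamma'
\end{equation}
for any two such sets. We rely on the following results.

\begin{theo}\label{AM}
{\rm (a) (Allard \cite[6.4]{All})} A sequence of integral varifolds whose weights and first variations are locally uniformly bounded has a subsequence converging to an integral varifold with locally bounded first variation.

{\rm (b) (Menne \cite{Men})} If $V$ is integral with multiplicity $\theta$ and has locally bounded first variation, then $\Gamma=\{\theta\geq1\}$ is $C^2$-rectifiable and $H_V=\h_\Gamma$ holds $\|V\|$ a.e.
\end{theo}

\subsection{Main theorem}
\begin{theo}\label{main}
Assume \eqref{eq} and \eqref{bd} with $p>1$, and choose a subsequence such that
\begin{equation}\label{conv}
\chi_{E_i}\to\chi_E\mbox{ in }L^1_{loc},\quad f_i\to f\mbox{ weakly in }W^{1,p},\quad V_{E_i}\to V\mbox{ as varifolds}.
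\end{equation}
Then the following hold.
\begin{enumerate}
\item[(1)] $V$ is integral. If $\theta$ is its multiplicity, the set $\Gamma:=\{\theta\geq1\}$ is $C^2$-rectifiable and contains $\Ha$ almost all of $\partial^*E\cap\Omega$.
\item[(2)] $\h_\Gamma=-f\nu_E$ holds $\Ha$ a.e.\ on $\Gamma$.
\item[(3)] $\h_\Gamma=0$ holds $\Ha$ a.e.\ on $\{\theta\geq2\}$, and $f=0$ holds $\Ha$ a.e.\ on $\partial^*E\cap\{\theta\geq2\}$.
\item[(4)] Suppose that $\frac{2n}{n+2}\leq p<\frac n2$ and let $q:=\frac{np}{n-p}-1\geq1$. Then $\delta V=-H_V\|V\|$ with $H_V=-f\nu_E$, and for $\tilde\Omega\subset\subset\Omega$
\[
\int_{\tilde\Omega}|H_V|^q\,d\|V\|\leq\int_{\tilde\Omega}|f|^q\,d\|V\|\leq c(n,p,c_0,\tilde\Omega,\Omega).
\]
\end{enumerate}
\end{theo}

By \eqref{loc}, claim (2) says that $\partial^*E$ itself satisfies \eqref{GT} almost everywhere, with no reference to $V$, and that the hidden boundary $\Gamma\setminus\partial^*E$ has zero approximate mean curvature. For $p=n/2$ and $n\geq3$, claim (4) with smaller exponents gives $H_V\in L^q_{loc}$ for all $q<n-1$.

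\subsection{The Mullins--Sekerka flow in higher dimensions}
Let $\T^n=\R^n/\mathbb Z^n$. The Mullins--Sekerka problem asks for sets $E(t)$ and a potential $u$ such that $\partial_t\chi_{E(t)}=\Delta u$ and \eqref{GT} holds with $f=u(\cdot,t)$.

\begin{theo}\label{MS}
Let $n\geq4$. Put $q=\frac{n+2}{n-2}$ if $n\geq5$, and take any $q\in[1,3)$ if $n=4$. Let $E_0\subset\T^n$ have finite perimeter and $0<|E_0|<1$. Then there exist sets $E(t)$, $t\geq0$, depending continuously on $t$ in $L^1$, and $u\in L^2_{loc}([0,\infty);W^{1,2}(\T^n))$ with the following properties.
\begin{enumerate}
\item[(1)] $E(0)=E_0$, $\partial_t\chi_{E(t)}=\Delta u$ in distributions, and for all $t$
\[
P(E(t);\T^n)+\frac12\int_0^t\!\!\int_{\T^n}|\nabla u|^2\leq P(E_0;\T^n).
\]
\item[(2)] For a.e.\ $t$, $\partial^*E(t)$ is $C^2$-rectifiable and $\h_{\partial^*E(t)}=-u(\cdot,t)\nu_{E(t)}$ holds $\Ha$ a.e.\ on it.
\item[(3)] For a.e.\ $t$, there is an integral varifold $V_t$ such that $\mu_{E(t)}\leq\|V_t\|$, $\|V_t\|(\T^n)\leq P(E_0;\T^n)$, $\delta V_t=-H_{V_t}\|V_t\|$ and $H_{V_t}=-u(\cdot,t)\nu_{E(t)}\in L^q(\|V_t\|)$.
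\end{enumerate}
\end{theo}

\begin{proof}
We follow the scheme of \cite{LS,R05}. Let $\mathcal C$ be the class of sets with volume $|E_0|$ and perimeter at most $P(E_0;\T^n)$, which is compact in $L^1$. Given $\tau>0$, start from $E^0=E_0$ and let $E^k$ minimize
\[
P(G;\T^n)+\frac1{2\tau}\|\chi_G-\chi_{E^{k-1}}\|^2_{\dot H^{-1}}
\]
among sets with $|G|=|E_0|$. The Euler--Lagrange equation is \eqref{eq} for the pair $(E^k,u^k)$, where $\Delta u^k=(\chi_{E^k}-\chi_{E^{k-1}})/\tau$ and the mean value $m^k$ of $u^k$ is the Lagrange multiplier. Since $\Delta u^k$ is bounded, so is $u^k$. Comparison with $E^{k-1}$ gives
\begin{equation}\label{disc}
P(E^k;\T^n)+\frac\tau2\int|\nabla u^k|^2\leq P(E^{k-1};\T^n).
\end{equation}
By compactness of $\mathcal C$, there are finitely many smooth vector fields such that each $G\in\mathcal C$ satisfies $\int_G\dv g\geq1$ for one of them. Inserting this field in \eqref{eq} and using the Poincar\'e inequality, we get $|m^k|\leq c(1+\|\nabla u^k\|_{L^2})$.

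Take $\tau_i\to0$, and let $E_i(t)$ and $u_i(t)$ be equal to $E^k$ and $u^k$ for $(k-1)\tau_i<t\leq k\tau_i$. Put $X:=W^{1,2}(\T^n)$. By \eqref{disc}, $u_i$ is bounded in $L^2(0,T;X)$ for each $T$, and
\[
\|\chi_{E_i(t)}-\chi_{E_i(s)}\|_{\dot H^{-1}}\leq c(|t-s|+\tau_i)^{1/2}.
\]
Thus, along a subsequence, $E_i(t)\to E(t)$ in $L^1$ for every $t$, the limit is continuous in $t$, and $u_i\to u$ weakly. Claim (1) follows.

Fix $T$. By Mazur's lemma there are convex combinations $\sum_{i\geq m}a_{mi}u_i$ converging to $u$ in $L^2(0,T;X)$, and we may assume that they converge in $X$ for a.e.\ $t$. By Fatou's lemma, for a.e.\ $t$ there is $L<\infty$ such that
\begin{equation}\label{maz}
\sum_{i\geq m}a_{mi}\|u_i(t)\|_X^2\leq L\quad\mbox{for infinitely many }m.
\end{equation}
Fix such a $t$. Then $\{u_i(t)\}$ has bounded subsequences. Theorem \ref{main} is local and applies to each of them, always with the same limit set $E(t)$. Hence $\partial^*E(t)$ is $C^2$-rectifiable, and the limit of every weakly convergent subsequence lies in
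\[
\mathcal A:=\{w\in X\,:\,\h_{\partial^*E(t)}=-w\nu_{E(t)}\ \ \Ha\mbox{ a.e.\ on }\partial^*E(t)\}.
\]
This affine subspace is closed, because convergence in $X$ implies $\Ha$ a.e.\ convergence of a subsequence.

Let $\ell$ be a continuous affine function on $X$ vanishing on $\mathcal A$, and let $M\geq1$. Along the indices with $\|u_i(t)\|_X\leq M$, we have $\ell(u_i(t))\to0$. For $m$ as in \eqref{maz}, the other indices contribute at most $cL/M$ to $\sum_ia_{mi}|\ell(u_i(t))|$. Letting $m\to\infty$ and then $M\to\infty$, we find $\ell(u(t))=0$. By the Hahn--Banach theorem $u(t)\in\mathcal A$, which is (2).

For (3), let $V_t$ be a varifold limit along a subsequence for which $u_i(t)\to w$ weakly. Apply Theorem \ref{main}(4) with $p=2$, or with a suitable $p<2$ if $n=4$, and note that $w=u(t)$ a.e.\ on $\partial^*E(t)$.
\end{proof}

\section{The estimates for the density ratio}
In this section we omit the index $i$. For use in Section 5, we allow an additional bounded term in the equation. Thus we assume that $E$ and $f\in W^{1,p}(\Omega)\cap L^\infty_{loc}(\Omega)$ satisfy \eqref{bd} and
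\begin{equation}\label{eql}
\delta V_E(g)=\int_E\dv(fg)+\int\lambda\,g\cdot\nu_E\,d\mu_E,\qquad|\lambda|\leq K,
\end{equation}
for all $g\in C^1_c(\Omega;\R^n)$, with a Borel function $\lambda$. Fix an open set $\Omega'\subset\subset\Omega$ and put $R:=\min\{1,\dist(\Omega',\partial\Omega)/2\}$. Constants $c$ depend only on $n,p,c_0,K$ and the domains involved.

The first lemma is the monotonicity formula, in which the term involving $f$ is kept as a volume integral, as in \cite{Sch}.

\begin{lemm}\label{mono}
For $x\in\Omega'$ and $0<r\leq R$,
\begin{equation}\label{monoeq}
\frac{\mu_E(B_r(x))}{r^{n-1}}\leq c\Big(1+\int_r^R\frac{ds}{s^{n-1}}\int_{B_s(x)}|\nabla f|\Big).
\end{equation}
\end{lemm}

\begin{proof}
We may assume that $x=0$ and, by \eqref{bd}, that $r\leq R/2$. Let $\eta$ be smooth and non-increasing, with $\eta=1$ on $[0,1/2]$ and $\eta=0$ on $[1,\infty)$. Put $m(s):=\int\eta(|y|/s)\,d\mu_E$, and let $a(s)$ and $b(s)$ be the averages of $|f|$ and $|\nabla f|$ over $B_s$. The field $g(y)=\eta(|y|/s)y$ satisfies $S\cdot\nabla g\geq(n-1)\eta+\eta'|y|/s$ for all hyperplanes $S$. Hence \eqref{eql} gives
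\[
(n-1)m(s)-sm'(s)\leq cs^n(a(s)+sb(s))+Ksm(s),
\]
and therefore $(e^{Ks}s^{1-n}m(s))'\geq-c(a(s)+sb(s))$. Differentiating the average of $|f(sy)|$ over $y\in B_1$, we find $|a'|\leq b$. It follows that
\[
\int_r^Ra(s)\,ds\leq Ra(R)+\int_r^Rsb(s)\,ds.
\]
Integration of the differential inequality over $(2r,R)$ now proves \eqref{monoeq}.
\end{proof}

For a Radon measure $\mu$ on $\R^n$, define
\[
\M\mu(x):=\sup_{r>0}r^{1-n}\mu(U_r(x)).
\]
With $\M\mu$ replaced by its supremum, the next inequality is that of Meyers and Ziemer \cite{MZ} used in \cite{TT}. Weighted forms of this kind are known (compare \cite{PR}), and we recall the short proof.

\begin{theo}\label{MZ}
For every Lipschitz function $\phi$ with compact support,
\begin{equation}\label{MZeq}
\int|\phi|\,d\mu\leq c(n)\int|\nabla\phi|\,\M\mu\,dx .
\end{equation}
If $\M\mu$ is bounded, then $\int|\phi|\,d\mu\leq c(n)\sup\M\mu\,\|\nabla\phi\|_{L^1}$ for all compactly supported $\phi\in W^{1,1}(\R^n)$.
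\end{theo}

\begin{proof}
Let $G$ be a bounded open set of finite perimeter. Each $x\in G$ is the center of a ball $U_r(x)$ of which $G$ occupies exactly half the volume. The relative isoperimetric inequality gives $P(G;U_r(x))\geq r^{n-1}/c(n)$. For $y\in U_r(x)$ we have $\mu(U_{5r}(x))\leq(6r)^{n-1}\M\mu(y)$. Thus
\[
\mu(U_{5r}(x))\leq c(n)\int_{U_r(x)}\M\mu\,d\mu_G,
\]
and the Vitali covering lemma gives $\mu(G)\leq c(n)\int\M\mu\,d\mu_G$. Taking $G=\{|\phi|>t\}$ and using the coarea formula, we obtain \eqref{MZeq}. If $\M\mu$ is bounded, then $\mu\ll\Ha$, and the last claim follows by mollification and Fatou's lemma.
\end{proof}

\begin{lemm}\label{HLS}
If $1<p<n/2$, then $\|\M(\mu_E\res\Omega')\|_{L^{np/(n-2p)}(\Omega')}\leq c$.
\end{lemm}

\begin{proof}
Here $n\geq3$.By \eqref{monoeq}, \eqref{bd} and Fubini's theorem, for $x\in\Omega'$,
\[
\M(\mu_E\res\Omega')(x)\leq c\Big(1+\int_\Omega\frac{|\nabla f(y)|}{|x-y|^{n-2}}\,dy\Big).
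\]
The Hardy--Littlewood--Sobolev inequality gives the claim.
\end{proof}

The following theorem replaces the uniform density bound of the subcritical theory. It is valid for all $p>1$.

\begin{theo}\label{cut}
There is $\Theta_0\geq1$, with the same dependence as $c$, such that for each $\Theta\geq\Theta_0$ there is an open set $O\subset\Omega$ with the following properties. Write $V^\Theta$ for the restriction of $V_E$ to $\Omega'\setminus O$. Then
\begin{gather}
\mu_E(O)\leq c\,\Theta^{1-p},\qquad\sup\M\|V^\Theta\|\leq c\,\Theta,\label{cut1}\\
\Big|\delta V^\Theta(g)-\int(f+\lambda)\,g\cdot\nu_E\,d\|V^\Theta\|\Big|\leq c\,\Theta^{1-p}\sup|g|\label{cut2}
\end{gather}
for all $g\in C^1_c(\Omega';\R^n)$.
\end{theo}

\begin{proof}
For $x\in\Omega'$, let $\rho(x)$ be the supremum of the radii $s\in(0,R]$ such that
\[
\int_{B_s(x)}|\nabla f|^p>\Theta^ps^{n-2},
\]
and let $\rho(x)=0$ if there is no such radius. By \eqref{bd}, we can choose $\Theta_0$ so that $\rho\leq R/10$. For $\rho(x)<s\leq R$, the H\"older inequality gives
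\[
s^{1-n}\int_{B_s(x)}|\nabla f|\leq c\,\Theta s^{1-\frac2p}.
\]
The right-hand side is integrable at $s=0$ because $p>1$. Lemma \ref{mono} therefore shows that
\begin{equation}\label{stop}
\mu_E(B_r(x))\leq c\,\Theta r^{n-1}\quad\mbox{for }\rho(x)<r\leq R .
\end{equation}

By the Vitali covering lemma there are disjoint balls $B_{\rho_k}(x_k)$, with $\rho_k=\rho(x_k)>0$, such that the balls $B_{5\rho_k}(x_k)$ cover $\{\rho>0\}$. By continuity in $s$, we have $\int_{B_{\rho_k}(x_k)}|\nabla f|^p\geq\Theta^p\rho_k^{n-2}$, and so
\begin{equation}\label{sum}
\sum_k\rho_k^{n-2}\leq c\,\Theta^{-p}.
\end{equation}
The function $m_k(r):=\mu_E(B_r(x_k))$ is non-decreasing, and $m_k(10\rho_k)\leq c\,\Theta\rho_k^{n-1}$ by \eqref{stop}. Hence it is differentiable at some $r_k\in(5\rho_k,10\rho_k)$ with $m_k'(r_k)\leq c\,\Theta\rho_k^{n-2}$. Define $O:=\bigcup_kU_{r_k}(x_k)$.

The first estimate in \eqref{cut1} follows from \eqref{stop} and \eqref{sum}. A ball meeting $\Omega'\setminus O$ is contained in a ball of twice the radius whose center satisfies $\rho=0$. So the second estimate follows from \eqref{stop} and \eqref{bd}.

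To prove \eqref{cut2}, take smooth functions $0\leq\zeta_k\leq1$ which vanish on $B_{r_k}(x_k)$, equal $1$ outside $B_{r_k+\delta}(x_k)$, and satisfy $|\nabla\zeta_k|\leq2/\delta$. By \eqref{GG}, the right-hand side of \eqref{eql} is $\int(f+\lambda)g\cdot\nu_E\,d\mu_E$. Use $\zeta_1\cdots\zeta_Ng$ as a test field. As $\delta\to0$, the terms containing some $\nabla\zeta_k$ are bounded by
\[
2\sup|g|\sum_{k\leq N}m_k'(r_k)\leq c\,\Theta^{1-p}\sup|g|.
\]
In the other terms we let $\delta\to0$ and then $N\to\infty$, using dominated convergence and $\mu_E(\partial B_{r_k}(x_k))=0$. This gives \eqref{cut2}.
\end{proof}

\section{Rectifiability and integrality of the limit varifold}
We now return to sequences and prove the law with multiplicity.

\begin{theo}\label{avg}
Suppose that $E_i$, $f_i\in W^{1,p}(\Omega)\cap L^\infty_{loc}(\Omega)$ and $\lambda_i$ satisfy \eqref{bd}, \eqref{eql} and \eqref{conv} with fixed $c_0$ and $K$. Suppose also that $\lambda_i\nu_{E_i}\mu_{E_i}\to b\|V\|$ as measures, where $b$ is a bounded Borel vector field. Then claim {\rm(1)} of Theorem \ref{main} holds, and
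\begin{equation}\label{avgeq}
-\theta\h_\Gamma=f\nu_E+\theta b\quad\Ha\mbox{ a.e.\ on }\Gamma .
\end{equation}
\end{theo}

\begin{proof}
Fix open sets $\Omega''\subset\subset\Omega'\subset\subset\Omega$. Let $O_i$ and $V_i^\Theta$ be given by Theorem \ref{cut}. For $M\geq1$, let $T_M$ denote truncation at the levels $\pm M$. Apply Theorem \ref{MZ} to $\|V_i^\Theta\|$ and to the product of $(|f_i|-M)_+$ with a cut-off function. By \eqref{cut1}, and by the H\"older and Chebyshev inequalities,
\begin{equation}\label{tail}
\int_{\Omega''}|f_i-T_Mf_i|\,d\|V_i^\Theta\|\leq c\,\Theta\int_{\{|f_i|>M\}}(|\nabla f_i|+|f_i|)\leq c\,\Theta M^{1-p}.
\end{equation}
With $M=1$, this and \eqref{cut2} bound the first variation of $V_i^\Theta$ in $\Omega''$ independently of $i$. By Theorem \ref{AM}(a), a subsequence converges in $\Omega''$ to an integral varifold $V^\Theta$ with bounded first variation. Let $\theta^\Theta$ be its multiplicity. We have $V^\Theta\leq V$, and \eqref{cut1} gives
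\begin{equation}\label{TV}
(\|V\|-\|V^\Theta\|)(\Omega'')\leq c\,\Theta^{1-p}.
\end{equation}
Thus $V$ is, in $\Omega''$, a limit in total variation of integral varifolds, and so it is integral. As the multiplicities are integers, the set $\Gamma_\Theta:=\Omega''\cap\{\theta^\Theta=\theta\geq1\}$ satisfies
\begin{equation}\label{GTh}
\Ha(\Gamma\cap\Omega''\setminus\Gamma_\Theta)\leq c\,\Theta^{1-p}.
\end{equation}
By Theorem \ref{AM}(b) and \eqref{loc}, it follows that $\Gamma\cap\Omega''$ is $C^2$-rectifiable and that $H_{V^\Theta}=\h_\Gamma$ a.e.\ on $\Gamma_\Theta$. Lower semicontinuity of the perimeter gives $\mu_E\leq\|V\|$. This proves (1).

For fixed $M$, we have $T_Mf_i\to T_Mf$ weakly in $W^{1,p}_{loc}$, while $\chi_{E_i}\to\chi_E$ in $L^{p/(p-1)}_{loc}$. Hence \eqref{GG} shows that
\[
\int T_Mf_i\,g\cdot\nu_{E_i}\,d\mu_{E_i}\to\int T_Mf\,g\cdot\nu_E\,d\mu_E
\]
for $g\in C^1_c(\Omega'';\R^n)$. In \eqref{cut2}, replace $f_i$ by $T_Mf_i$ using \eqref{tail}, and write $\|V_i^\Theta\|=\mu_{E_i}-\mu_{E_i}\res O_i$. In the limit,
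\begin{align*}
\Big|\delta V^\Theta(g)&-\int_\Gamma(T_Mf\,\nu_E+\theta b)\cdot g\,d\Ha\Big|\\
&\leq(M+K)\int|g|\,d(\|V\|-\|V^\Theta\|)+c(\Theta^{1-p}+\Theta M^{1-p})\sup|g|.
\end{align*}
All the measures here are finite, so the inequality extends to bounded Borel fields $g$. Take $g$ vanishing outside $\Gamma_\Theta$, and also on a $\|V^\Theta\|$-null set which carries the singular part of $\delta V^\Theta$. Then the first term on the right is zero, and we obtain
\[
\int_{\Gamma_\Theta}|\theta\h_\Gamma+T_Mf\,\nu_E+\theta b|\,d\Ha\leq c(\Theta^{1-p}+\Theta M^{1-p}).
\]
Let first $M\to\infty$, using Fatou's lemma, and then $\Theta\to\infty$, using \eqref{GTh}. This proves \eqref{avgeq}.
\end{proof}

\section{The mean curvature of the limit varifold}
To remove $\theta$ from \eqref{avgeq}, we use the following lemma. Its proof is given at the end of the section.

\begin{lemm}\label{sheet}
Suppose that $E$ and $f\in W^{1,p}(\Omega)\cap L^\infty_{loc}(\Omega)$ satisfy \eqref{eq}. Let $D\subset\subset\Omega$ be an open ball and let $K>0$. Then the functional
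\[
J(G):=P(G)-\int_G(f+K)
\]
has a minimizer $F$ among the sets $G\subset E\cap D$ such that, with $N:=D\cap\partial^*F\setminus\partial^*E$,
\begin{equation}\label{sheeteq}
\delta V_F(g)=\int_F\dv(fg)+K\int_Ng\cdot\nu_F\,d\mu_F\quad\mbox{for all }g\in C^1_c(D;\R^n).
\end{equation}
\end{lemm}

\begin{proof}[Proof of Theorem \ref{main}]
Theorem \ref{avg} with $\lambda_i=0$ gives (1) and
\begin{equation}\label{mult}
-\theta\h_\Gamma=f\nu_E\quad\Ha\mbox{ a.e.\ on }\Gamma.
\end{equation}
We claim that the set
\[
Z:=\{x\in\Omega\cap\partial^*E\,:\,-\h_\Gamma(x)\cdot\nu_E(x)<f(x)\}
\]
is $\Ha$-null. The same claim for the pairs $(\Omega\setminus E_i,-f_i)$ gives the opposite inequality, so $-\h_\Gamma\cdot\nu_E=f$ a.e.\ on $\partial^*E$. Together with \eqref{mult}, this proves (2) and (3).

Suppose that $\Ha(Z)>0$. We may assume that $|\nabla f_i|$ converges weakly in $L^p$ to some function $\gamma$. By the density theorems for Radon measures, we can choose $x_0\in Z$ at which $V$ has the approximate tangent plane $\nu_E(x_0)^\perp$ and
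\[
\lim_{r\to0}r^{1-n}\Big(\|V\|(B_r(x_0)\setminus Z)+\int_{B_r(x_0)}(|f|+\gamma)\Big)=0 .
\]
Assume that $x_0=0$ and $\nu_E(0)=e_n$, and take $r_k\to0$. We dilate by the factor $1/r_k$ and mark the dilated objects with a superscript $k$. In particular $f_i^k(y)=r_kf_i(r_ky)$ and $\gamma^k(y)=r_k^2\gamma(r_ky)$. Equation \eqref{eq} and the inequality defining $Z$ are invariant under this change. Put $U^-:=U_1\cap\{y_n<0\}$. As $k\to\infty$, we have $E^k\cap U_1\to U^-$ in $L^1$, and for each $t>0$
\begin{equation}\label{blow}
\begin{gathered}
\|V^k\|(B_1\cap\{y_n\leq-t\})\to0,\qquad\|V^k\|(B_1\setminus Z^k)\to0,\\
\epsilon_k:=\int_{U_1}(|f^k|+\gamma^k)\to0 .
\end{gathered}
\end{equation}

Apply Lemma \ref{sheet} to $E_i^k$ and $f_i^k$ with $D=U_1$ and $K=5n$, and call the resulting sets $F_i^k$ and $N_i^k$. Comparison with the empty set gives $P(F_i^k)\leq K|U_1|+\int_{U_1}|f_i^k|$. For each $k$, choose a subsequence in $i$ along which $F_i^k\to F^k$ in $L^1$, $V_{F_i^k}\to W^k$ as varifolds in $\R^n$, and
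\[
\mu_{F_i^k}\res N_i^k\to\sigma^k,\qquad K\nu_{F_i^k}\,\mu_{F_i^k}\res N_i^k\to b^k\|W^k\|
\]
as measures. Then $F^k\subset E^k$ and $\mu_{F^k}\leq\|W^k\|$. By the definition of $N_i^k$,
\begin{equation}\label{share}
\|W^k\|\leq\|V^k\|+\sigma^k\quad\mbox{in }U_1 .
\end{equation}

\emph{Step 1: $W^k$ is close to a single sheet.}
After passing to a subsequence, $F^k\to F\subset U^-$ and $\|W^k\|\to\omega$, with $\mu_F\leq\omega$. Let $G\subset U^-$ have finite perimeter and let $t>0$. The set $G\cap\{y_n<-t\}\cap E_i^k$ is a competitor for $F_i^k$. Since intersection with a half-space does not increase the perimeter, its perimeter is at most
\[
P(G)+\mu_{E_i^k}(B_1\cap\{y_n\leq-t\}).
\]
We use the minimality of $F_i^k$ and let $i\to\infty$, $k\to\infty$ and $t\to0$, in this order. By \eqref{blow},
\[
\omega(\R^n)-K|F|\leq P(G)-K|G| .
\]
The choice $G=F$ shows that $\omega=\mu_F$. By lower semicontinuity of the perimeter, it follows that
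\begin{equation}\label{one}
(\|W^k\|-\mu_{F^k})(\R^n)\to0 .
\end{equation}
It also follows that $F$ minimizes $P(G)-K|G|$ among subsets of $U^-$.

Let $U=U_{1/4}(a)\subset U^-$. The divergence theorem for the field $4(y-a)$ gives $P(F\cap U)\geq4n|F\cap U|$, and $P(U)=4n|U|$. Hence
\[
P(F\cup U)\leq P(F)+P(U)-P(F\cap U)\leq P(F)+4n|U\setminus F| .
\]
Since $K>4n$, minimality forces $|U\setminus F|=0$. Such balls cover $U^-\cap U_{1/2}$. Therefore $F=U^-$ in $U_{1/2}$, and
\begin{equation}\label{flat}
\|W^k\|\to\Ha\res\{y_n=0\}\quad\mbox{in }U_{1/2}.
\end{equation}

\emph{Step 2: most of this sheet is in contact.}
Take $\phi,\psi\in C^1_c(U_{1/2};[0,1])$ with $\phi=1$ on $B_{1/4}$ and $\psi=1$ on $\spt\phi$. Write $\nu=\nu_{F_i^k}$. Since $|\nu-e_n|^2=2-2\nu\cdot e_n$,
\[
\tau_k:=\lim_{i\to\infty}\int\psi|\nu-e_n|^2\,d\mu_{F_i^k}=2\|W^k\|(\psi)-2\int_{F^k}\partial_n\psi ,
\]
and $\tau_k\to0$ by Step 1. Use \eqref{sheeteq} with $g=\phi e_n$, whose tangential divergence is bounded by $|\nabla\phi||\nu-e_n|$. We get
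\[
K\int_{N_i^k}\phi\,\nu\cdot e_n\,d\mu_{F_i^k}\leq c\int\psi|\nu-e_n|\,d\mu_{F_i^k}+c\int_{U_1}(|f_i^k|+|\nabla f_i^k|).
\]
Using $1=\nu\cdot e_n+\frac12|\nu-e_n|^2$ and the Cauchy--Schwarz inequality, and letting $i\to\infty$, we find
\[
\sigma^k(B_{1/4})\leq c(\tau_k^{1/2}+\tau_k+\epsilon_k)\to0.
\]
By \eqref{share} and \eqref{blow},
\begin{equation}\label{inZ}
\|W^k\|(B_{1/4}\setminus Z^k)\to0 .
\end{equation}

\emph{Step 3: the contradiction.}
Fix $k$. By \eqref{sheeteq}, Theorem \ref{avg} applies to the sequence $F_i^k$ in $U_1$. In particular $W^k$ is integral there, with some multiplicity $\vartheta$. Wherever $\vartheta>\chi_{\partial^*F^k}$, we have $\vartheta\leq2(\vartheta-\chi_{\partial^*F^k})$. By \eqref{one}, the $\|W^k\|$ measure of this set tends to zero. In view of \eqref{flat} and \eqref{inZ}, the set
\[
Y:=B_{1/4}\cap Z^k\cap\partial^*F^k\cap\{\vartheta=1\}
\]
has positive $\Ha$ measure for large $k$. Since $F^k\subset E^k$, we have $\nu_{F^k}=\nu_{E^k}$ on $Y$. By \eqref{avgeq} and \eqref{loc},
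\begin{equation}\label{onY}
-\h_{\Gamma^k}=f^k\nu_{E^k}+b^k\quad\Ha\mbox{ a.e.\ on }Y .
\end{equation}
The measure $K\nu_{F^k}\mu_{F^k}-b^k\|W^k\|$ is the limit of $K\nu_{F_i^k}\,\mu_{F_i^k}\res(\R^n\setminus N_i^k)$. Its variation is therefore at most $K\|W^k\|$. On $Y$ this says that $|K\nu_{E^k}-b^k|\leq K$, and so $b^k\cdot\nu_{E^k}\geq0$. Now \eqref{onY} gives $-\h_{\Gamma^k}\cdot\nu_{E^k}\geq f^k$ a.e.\ on $Y$, contrary to $Y\subset Z^k$. This proves the claim, and with it (2) and (3).

It remains to prove (4). Let $\tilde\Omega\subset\subset\Omega'\subset\subset\Omega$, and put $p^*=\frac{np}{n-p}$ and $s=\frac{np}{n-2p}$. By Lemma \ref{HLS} and Fatou's lemma, $\|\M(\|V\|\res\Omega')\|_{L^s(\Omega')}\leq c$. The exponent $q=p^*-1$ satisfies
\[
\frac{q-1}{p^*}+\frac1p+\frac1s=1.
\]
Thus, for $\phi\in C^\infty_c(\Omega')$, inequality \eqref{MZeq} for $|\phi|^q$ and the H\"older and Sobolev inequalities give
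\[
\int|\phi|^q\,d\|V\|\leq c\|\phi\|_{L^{p^*}}^{q-1}\|\nabla\phi\|_{L^p}\leq c\|\nabla\phi\|_{L^p}^q .
\]
We apply this to mollifications of the product of $f$ with a cut-off function. Since $\|V\|\ll\Ha$, Fatou's lemma gives the stated bound for $f$. In particular $f\in L^1_{loc}(\mu_E)$. Passing to the limit in \eqref{eq}, and using \eqref{GG} and \eqref{mult}, we obtain
\[
\delta V(g)=\int_E\dv(fg)=\int f\,g\cdot\nu_E\,d\mu_E=-\int\h_\Gamma\cdot g\,d\|V\| .
\]
With (2), this proves (4).
\end{proof}

\begin{proof}[Proof of Lemma \ref{sheet}]
The main point is to show that $F$ has bounded mean curvature. The bound is allowed to depend on $\sup|f|$, since it is only used to exclude a singular part of $\delta V_F$.

Choose open balls $D\subset\subset D'\subset\subset D''\subset\subset\Omega$ with $\mu_E(\partial D')=0$, and put $\Lambda:=\|f\|_{L^\infty(D'')}$. Then $|H_{V_E}|\leq\Lambda$ in $D''$. Let $\Sigma:=\Omega\cap\spt\mu_E$. By the monotonicity formula \cite[Section 17]{Sim}, we have $\mu_E(B_r(x))\geq c_1r^{n-1}$ for some $c_1>0$ and all small $r$, uniformly for $x\in\Sigma$ in a compact subset of $D''$. In particular $\Ha(D''\cap\Sigma\setminus\partial^*E)=0$. We may take $E$ to be a union of components of $\Omega\setminus\Sigma$.

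If $\Sigma$ is empty, any minimizer of $J$ satisfies \eqref{sheeteq} by a first variation. Otherwise put
\[
d:=\dist(\cdot,\Sigma),\qquad E_s:=E\cap\{d>s\},\qquad A:=D'\cap\{0<d<s_0\},
\]
where $0<s_0<\dist(D',\partial D'')$.

\emph{Step 1: $\Delta d\leq\Lambda$ in $A$ in the sense of distributions.}
This is a form of the maximum principle for varifolds (compare \cite{Wh}). The function $d$ is locally semiconcave in $A$. So it is enough to prove the inequality at each point $x\in A$ where $d$ has a second order Taylor expansion.

Let $x_0\in\Sigma\cap D''$ be a nearest point to $x$, and let $e:=\nabla d(x)=(x-x_0)/|x-x_0|$ and $Q:=\nabla^2d(x)$. Since $d$ is affine on the segment from $x_0$ to $x$, we have $e\cdot Qe=0$. For $y\in\Sigma$ we have $d(x+y-x_0)\leq d(x)$. Hence, for any $\delta>0$, the function
\[
\psi_0(y):=e\cdot(y-x_0)+\tfrac12(y-x_0)\cdot(Q-\delta I)(y-x_0)
\]
is negative on $\Sigma\setminus\{x_0\}$ near $x_0$.

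Suppose that $\operatorname{tr}Q>\Lambda$. If $\delta$ is small and $L$ is large, then $S\cdot(Q-\delta I+Le\otimes e)>\Lambda$ for all hyperplanes $S$. Indeed, this holds for $S$ near $e^\perp$ by continuity, and for the other $S$ the term $L|Se|^2$ dominates. Thus $\psi:=\exp(L\psi_0)-1$ satisfies $S\cdot\nabla^2\psi>\Lambda|\nabla\psi|$ for all $S$ in a small ball about $x_0$. For small $\delta'>0$, the field $g=(\psi+\delta')_+^2\nabla\psi$ vanishes on $\Sigma$ near the boundary of this ball. After a cut-off it is thus an admissible test field. We have $S\cdot\nabla g\geq\Lambda|g|$, with strict inequality near $x_0$. Hence $\delta V_E(g)>\Lambda\int|g|\,d\mu_E$, a contradiction.

\emph{Step 2: if $G\subset E_t\cap D$ for some $t>0$ and $P(G)<\infty$, then for $0<s<s_0$}
\begin{equation}\label{cal}
P(G\cap E_s)\leq P(G)+\Lambda|G\setminus E_s| .
\end{equation}
Let $\eta=1$ on $[0,s]$ and $\eta=0$ on $[s+\delta,\infty)$, with $\eta$ affine in between and $s+\delta<s_0$. Test Step 1 with the product of $\eta(d)$ and a mollification of $\chi_G$. This function has compact support in $A$. Using $|\nabla d|=1$ a.e.\ in $A$ and removing the mollification, we get
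\[
\int_G|\eta'(d)|\leq\int\eta(d)\,d\mu_G+\Lambda\int_G\eta(d).
\]
Therefore the total variation of $\chi_G(1-\eta(d))$ is at most $P(G)+\Lambda\int_G\eta(d)$. Letting $\delta\to0$ proves \eqref{cal}.

\emph{Step 3: there are $s_j\to0$ such that, for every $G\subset E\cap D$,}
\begin{equation}\label{inner}
\limsup_{j\to\infty}P(G\cap E_{s_j})\leq P(G).
\end{equation}
We use the following fact \cite[Theorem 2.104]{AFP}. If a compact countably $\Ha$-rectifiable set admits a Radon measure $\mu\ll\Ha$ with $\mu(B_r(x))\geq c_1r^{n-1}$ for all its points $x$ and all $r<1$, then its Minkowski content equals its $\Ha$ measure. Applying this to the intersections of $\Sigma$ with closed balls slightly larger than $D'$, we get
\[
\limsup_{s\to0}s^{-1}|D'\cap\{d<s\}|\leq2P(E;D').
\]
By the coarea formula, $s^{-1}|D'\cap\{d<s\}|$ is the average over $t\in(0,s)$ of
\[
P(E_t;D')+P(\{d>t\}\setminus E;D').
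\]
As $t\to0$, each of these two terms has lower limit at least $P(E;D')$. So there are $s_j\to0$ with $P(E_{s_j};D')\to P(E;D')$. Now
\[
P(G\cap E_{s_j})+P(G\cup E_{s_j};D')\leq P(G)+P(E_{s_j};D')
\]
and $G\cup E_{s_j}\to E$ in $L^1(D')$. Lower semicontinuity gives \eqref{inner}.

\emph{Step 4: conclusion.}
Let $F_j$ minimize $J$ among subsets of $E_{s_j}\cap D$, and let $g\in C^1_c(D;\R^n)$. For small $|t|$, the image $G_t$ of $F_j$ under $y\mapsto y+tg(y)$ lies in $E_{s_j/2}\cap D$. From $J(F_j)\leq J(G_t\cap E_{s_j})$ and \eqref{cal}, we obtain
\[
P(F_j)\leq P(G_t)+(2\Lambda+K)|F_j\triangle G_t| .
\]
Since $|F_j\triangle G_t|\leq|t|\int|g|\,d\mu_{F_j}+o(t)$, it follows that
\begin{equation}\label{bdH}
|\delta V_{F_j}(g)|\leq(2\Lambda+K)\int|g|\,d\mu_{F_j}.
\end{equation}
A subsequence of $F_j$ converges in $L^1$ to some $F\subset E\cap D$. By \eqref{inner}, $\limsup_jJ(F_j)\leq J(G)$ for all $G\subset E\cap D$. So $F$ is a minimizer, and the choice $G=F$ shows that $P(F_j)\to P(F)$. By Reshetnyak's continuity theorem \cite[Theorem 2.39]{AFP}, $V_{F_j}\to V_F$. Hence \eqref{bdH} holds for $F$, and $\delta V_F=-H_{V_F}\mu_F$ in $D$ with bounded $H_{V_F}$.

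Deformations supported in $D\setminus\Sigma$ preserve the constraint, so $H_{V_F}=-(f+K)\nu_F$ a.e.\ there. Almost every point of $D\cap\partial^*F\cap\Sigma$ belongs to $\partial^*E$, and $\nu_F=\nu_E$ at such points because $F\subset E$. By Theorem \ref{AM}(b) and \eqref{loc}, we have $H_{V_F}=H_{V_E}=-f\nu_F$ a.e.\ on this set. With \eqref{GG}, this proves \eqref{sheeteq}.
\end{proof}

\section{Concluding remarks}
Theorem \ref{main}(2) fails for $p=1$. Let $\Omega=U_2$, $E_i=U_1$ and
\[
f_i(x)=(n-1)\big(1-i\,\big||x|-1\big|\big)_+ .
\]
Then \eqref{eq} holds and $f_i$ is bounded in $W^{1,1}$. However $f_i\to0$ in $L^1$, while the limit interface is the unit sphere.

The exponents in Theorem \ref{main}(4) cannot be improved. Let $1<p<n/2$ and $p^*=np/(n-p)$, and choose $1<\beta<n/p^*$. Put $R_k=2^{-k}$, $r_k=R_k^\beta/2$ and $a_k=8R_ke_1$, and let $\Omega=U_{10}$. Inside $U_{R_k}(a_k)$ place disjoint closed balls of radius $r_k$, in number comparable to $(R_k/r_k)^n$. Let $E_i$ be the union of these balls for $k\leq i$. For $k\leq i$, let $f_i=(n-1)/r_k$ on $U_{R_k}(a_k)$, and cut it off in $U_{2R_k}(a_k)$. Then \eqref{eq} holds, and so does \eqref{bd}, because $\sum R_k^{n-\beta}$ and $\sum R_k^{n-p-\beta p}$ converge. The limit has unbounded density ratios, and $\int|\h_\Gamma|^q\,d\|V\|$ is comparable to
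\[
\sum_kR_k^{\,n-\beta(q+1)} .
\]
For any $q>p^*-1$, this diverges when $\beta$ is close to $n/p^*$. If $p<2n/(n+2)$ we may take $q=1$, and then $V$ does not have locally bounded first variation.

The orientation in \eqref{GT} is essential. For the vectorial law $H=v^\perp$ of \cite{TT}, take about $s^{1-n}$ concentric spheres with radii in $[s,2s]$. Let $v=-(n-1)x/|x|^2$ on this annulus, cut off at scale $s$. Then $\int|\nabla v|^p\leq cs^{n-2p}$ stays bounded for $p\leq n/2$, while the area concentrates at a point as $s\to0$. For sharp interfaces, the threshold $n/2$ is therefore optimal in the vectorial problem, although it plays no role in the validity of the scalar law.

Two questions are not addressed here. First, we have assumed that each $f_i$ is locally bounded, which is not required in \cite{Sch} when $p>n/2$. The assumption is used mainly in Lemma \ref{sheet}, and we do not know whether it can be dropped for $p\leq n/2$. Second, our results concern sharp interfaces. Their analogue for diffused interfaces would need, in addition, estimates for the discrepancy outside the set removed in Theorem \ref{cut}.

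\end{document}
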